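# Optimal Contention Resolution without a Global Clock

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the contention resolution problem, an adversary wakes up $n$ parties at times of its choice, and each party must transmit alone on a shared channel. We consider acknowledgement-based protocols, in which parties know neither $n$ nor the global time and learn only whether their own transmissions succeed. De Marco and Stachowiak (PODC 2017) placed the optimal high-probability latency between $n\log n/(\log\log n)^2$ and $n\log^2 n/\log\log n$. Cai et al. (2026) closed this gap for memoryless protocols, which transmit independently in different slots.

We close it for all protocols. The optimal latency is $\Theta(n\log^2 n/\log\log n)$ with high probability and $\Theta(n\log n/\log\log n)$ in expectation. We also determine the trade-off between the two measures, and here correlation helps. Subject to latency $n\log^{O(1)}n$ with high probability, the optimal expected latency is $\Theta(n\log^2 n/(\log\log n)^3)$, which no memoryless protocol achieves.

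## 1 Introduction

In 1976, Metcalfe and Boggs [12] described how the stations of an Ethernet share a cable without a coordinator. Their design addresses the following problem.

> Parties wake up at unknown times, each holding one message. In every time slot, a party may transmit or stay silent. A party that transmits alone succeeds and leaves. If several transmit, they all fail and must try again. How soon after waking up can a party hope to succeed?

The time from waking up to succeeding is the party's *latency*. We study the version in which parties have the least information. They run the same randomized protocol, do not know their number $n$, and count slots only from their own wake-up. They also cannot listen to the channel, so the only feedback is the acknowledgement of a success.

Even a central scheduler needs $n$ slots. De Marco and Stachowiak [7], see also [6], gave a protocol with latency $O(n\log^2 n/\log\log n)$ with high probability, and they ruled out $o(n\log n/(\log\log n)^2)$.

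A protocol is *memoryless* if it transmits independently in different slots, with a probability that depends on the time since wake-up. Cai, Chen, Du, Kopelowitz, Pettie, and Plosk [4] obtained tight bounds for this class: $\Theta(n\log^2 n/\log\log n)$ with high probability and $\Theta(n\log n/\log\log n)$ in expectation. They also showed that a memoryless protocol cannot combine expected latency $o(n\log^2 n/(\log\log n)^2)$ with high-probability latency $n\log^{O(1)}n$.

These results leave open what correlated transmissions can achieve. Even the usual form of exponential backoff, which picks one slot from each of a sequence of windows, is not memoryless. For general protocols, we know of no improvement on the lower bound of [7], and of no superlinear lower bound on the expected latency.

### 1.1 Our Contribution

We determine the optimal latency of general protocols under both measures, together with the trade-off between them.

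**Theorem (Theorems 1 and 2, informal).** *For $1\le g\le\log n$, there is a protocol with expected latency $O(F)$ and high-probability latency $F\cdot2^{O(\sqrt{(\log n)/g})}$, where $F=gn\log n/\log\log n$. No protocol with such a high-probability latency has median latency $o(F)$. No protocol at all has expected latency $o(n\log n/\log\log n)$.*

The table lists four consequences. Our upper bounds hold against an adaptive adversary. Our lower bounds hold against an oblivious adversary, for infinitely many $n$.

| Objective | Memoryless protocols [4] | All protocols (this paper) |
|---|---|---|
| High-probability latency | $\Theta\big(\frac{n\log^2n}{\log\log n}\big)$ | $\Theta\big(\frac{n\log^2n}{\log\log n}\big)$ |
| Expected latency | $\Theta\big(\frac{n\log n}{\log\log n}\big)$ | $\Theta\big(\frac{n\log n}{\log\log n}\big)$ |
| Expected latency, given $n\log^{O(1)}n$ with high probability | $\Omega\big(\frac{n\log^2n}{(\log\log n)^2}\big)$ | $\Theta\big(\frac{n\log^2n}{(\log\log n)^3}\big)$ |
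| High-probability latency, given optimal expected latency | | $n\,2^{\Theta(\sqrt{\log n})}$ |

In asking whether correlated rounds can beat independent ones, we follow the work of Cembrano, Fischer, and Klimm [5] on symmetric rendezvous. They start from a strategy with independent rounds and partition the choices available in a round into cliques. They then correlate the rounds by prescribing whether they use the same clique or different ones, while the choice inside a clique stays uniform. The analysis is carried out after contracting each clique to a point.

For the upper bound, we use windows of slots, which resemble their cliques. We keep the marginal transmission probabilities of a memoryless protocol, but force consecutive attempts into different windows. Once the channel is lightly loaded, the main risk for a memoryless party is that it makes too few attempts. The correlation removes this risk. For $g=1$, the probability of failing for $k$ further doublings of the waiting time drops from $2^{-O(k)}$ to $2^{-\Omega(k^2)}$.

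For the lower bound, we contract intervals of slots into *cells* and ask whether a party's attempts fall into the same few cells or into many different ones. In the first case, the adversary can guess the cells and jam them. In the second case, the parties' schedules form an expanding hypergraph, which lets the adversary jam longer intervals more cheaply. Cheaper jamming in turn forces the protocol to use more cells. Iterating this argument gives the tight bound.

### 1.2 Structure of the Paper

Section 2 defines the model and our protocols. Section 3 illustrates jamming in the simple case of protocols that transmit very often. Section 4 proves the upper bound, by bounding the number of busy slots and then applying an encoding argument. Section 5 proves the lower bound: Lemma 5 turns cheap jamming into many occupied cells, and Lemma 8 turns many occupied cells into cheaper jamming. Two counting lemmas are proved in the appendix.

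### 1.3 Further Related Work

Windowed backoff goes back to Ethernet [12], and Bender et al. [2] analyzed it under batch and adversarial arrivals. Our protocols belong to this family. What is new about them is the latency trade-off and its optimality.

Jamming a channel with a Poisson stream of parties goes back to Kelly and MacPhee [10] and Aldous [1]. Goldberg and Lapinskas [9] recently proved that such a stream makes every backoff protocol unstable. Random wake-ups, and the distinction between slots of high and low contention, are also used in [4, 7]. Our use of expansion to confine a peeling process is borrowed from the analysis of sparse-graph codes [8, 13].

Parties with more information can do better. A global clock allows latency $n(\log\log n)^{1+o(1)}$ [4], and listening to the channel allows constant throughput [3].

## 2 Preliminaries

Logarithms are to base 2. Slots are integers, and intervals of slots are sets of integers. A party woken at time $\tau$ has *age* $a$ in slot $\tau+a$.

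Until a party succeeds, it receives the same feedback after every transmission. It may therefore draw all its random choices in advance. A *protocol* is thus a distribution over *schedules* $A\subseteq\{1,2,\dots\}$. Each party draws a schedule independently and transmits at the ages in $A$ until it succeeds. Its latency is its age at that point. We set the latency to $\infty$ if it never succeeds, and to $0$ if it is never woken.

A slot is *busy* if at least one party transmits, and a *collision* if at least two do. It is *quiet* if it is not a collision.

An *oblivious* adversary chooses the wake-up times, possibly at random, independently of the schedules. An *adaptive* adversary may also use the record of who has transmitted so far. We single out one party as the *target*. For adversaries that wake at most $n$ parties, define:

- $E(n)$ as the supremum of the target's expected latency;
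- $L(n,\varepsilon)$ as the least $h$ such that, under every adversary, the target's latency exceeds $h$ with probability at most $\varepsilon$.

Markov's inequality gives $L(n,\varepsilon)\le E(n)/\varepsilon$. High-probability latency means $L(n,n^{-c})$ for a constant $c>0$. Increasing $c$ by one gives a guarantee for all parties simultaneously.

### 2.1 Window-based Protocols

Call $g\colon[1,\infty)\to[1,\infty)$ *admissible* if $g(1)=1$, $g(x)$ is non-decreasing, and $g(x)/x$ is non-increasing. Let
$$F_g(n)=\frac{n\,g(\log n)\log n}{\log\log n}.$$
We write $F_1$ for the case $g\equiv1$.

*Phase* $j\ge0$ of a party consists of the ages in $[2^j,2^{j+1})$. Let $s_0=1$, and let $s_j=2^{\lfloor\log g(j)\rfloor}$ for $j\ge1$. The protocol $\mathrm{WIN}(g)$ divides phase $j$ into $s_j$ windows of equal length. It chooses one age from each window, uniformly and independently.

We have $s_j\le s_{j+1}\le2s_j$, so window lengths never decrease. Also, $s_j\le j$ for $j\ge1$. For $g\equiv1$, the protocol is windowed binary exponential backoff.

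### 2.2 Basic Tools

If $X$ is Poisson with mean $\mu$, then Markov's inequality applied to $2^{-X}$ gives
$$\mathbb P[X\le a]\le2^ae^{-\mu/2}.\tag{1}$$
The same bound holds, with $\mu=Np$, for the number of successes in $N$ sequential trials that each succeed with conditional probability at least $p$. In particular, if such a sequence can never contain more than $a$ successes, then it contains more than $4a/p$ trials with probability at most $e^{-a}$.

**Lemma 1.** *Fix the wake-up times and schedules of some parties. If further parties are added, every transmission of the original execution still takes place.*

*Proof.* We show by induction on time that every party present in the original execution is present in the new one. A party that remains after a slot of the original execution was either silent or collided with another original party. By the induction hypothesis, the same happens in the new execution. ∎

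In the lower bounds we may assume that $\mathbb P[\min A=a_0]>0$ for some $a_0$, since otherwise nobody ever succeeds. Waking $O(\log(1/\eta))$ parties at time $u-a_0$ then makes slot $u$ a collision with probability at least $1-\eta$. We call this blocking $u$ by *brute force*. The implied constant depends on the protocol.

Some of our adversaries draw a Poisson number of parties. If this number exceeds their budget, they wake none of these parties, and we count this event as a failure of the adversary.

## 3 Warm-Up: Protocols That Transmit Too Often

If every slot appears in many schedules, then nobody ever succeeds. This argument, in the spirit of [7, 10], shows that a good protocol must transmit rarely.

**Lemma 2.** *Suppose that $L(n,1/2)\le n\log^2n$ for all large $n$. Then $\mathbb E|A\cap[1,T]|\le\log^4T$ for all large $T$.*

*Proof.* Suppose the conclusion fails for a large $T$. At each time in $[-T,T^2]$, wake a Poisson number of parties with mean $8/\log^3T$. Block all of $[-T,0]$ by brute force, using $O(T\log T)$ parties. Wake the target at time $0$.

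The number of Poisson parties scheduled for a given slot of $[1,T^2]$ is Poisson with mean at least $8\log T$. By (1), it is at most one with probability at most $2T^{-4}$. So with probability $1-o(1)$, the brute force works and every slot of $[1,T^2]$ is scheduled at least twice. By induction on time, all these slots are then collisions.

With probability $1-o(1)$, at most $n=\lceil10T^2/\log^3T\rceil$ parties are used. Hence $L(n,1/2)\ge T^2>n\log^2n$, a contradiction. ∎

This argument needs $\Omega(\log T)$ scheduled transmissions per slot. The tight bounds require a jam with only $O(\log\log T)$ per slot. Some parties then escape, and each escape frees further slots. Section 5 shows that correlations cannot turn these escapes into a cascade.

## 4 Beating Memoryless Protocols

**Theorem 1.** *Let $g$ be admissible and let $c>0$. Against an adaptive adversary, $\mathrm{WIN}(g)$ satisfies*
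$$E(n)=O(F_g(n))\qquad\text{and}\qquad L(n,n^{-c})\le F_g(n)\,2^{O\left(\sqrt{\log n/g(\log n)}\right)}.$$

Throughout this section, $n$ is sufficiently large.

### 4.1 Busy Slots

**Lemma 3.** *There is an absolute constant $C_0$ such that the following holds for each $j\ge\log n$. With probability at least $1-3e^{-(n+j)}$, the number of busy slots in the target's phase $j$ is at most*
$$B_j=\frac{C_0(n+j)\,j\,s_j}{\log\log n}.$$

*Proof.* Let $\nu=n+j$ and $\theta=\frac14\log\log n$. Given the past, the parties transmit independently in the next slot. Party $v$ does so with a probability $p_v$ that is either zero or the reciprocal of the number of slots left in its window. Let $\mu=\sum_vp_v$. We distinguish three kinds of slots.

*Slots where some $p_v=1$.* Here some party has chosen the last age of one of its windows. Over all parties and all windows, the number $X$ of such choices is a sum of independent indicators. Its mean is at most $n\sum_is_i^2/2^i\le7n$. Thus $\mathbb E\,2^X\le e^{7n}$, and $\mathbb P[X\ge12\nu]\le e^{-\nu}$.

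*Slots where $\mu>\theta$.* By Chebyshev's inequality, such a slot contains at least $\theta/2$ transmissions with conditional probability at least $1/2$.

An interval of $2^j$ slots meets at most $(j+1)s_j$ windows from phases $0,\dots,j$ of a given party, and at most $s_j+1$ of its later windows. The target's phase therefore contains at most $4njs_j$ transmissions. So at most $a=8\nu js_j/\theta$ of its slots contain $\theta/2$ or more transmissions. Since $a\ge\nu$, there are at most $4a$ slots of this kind, except with probability $e^{-\nu}$.

*All other slots.* Here every $p_v\le1/2$, so $1-p_v\ge4^{-p_v}$. The slot is a success with probability at least $\mu4^{-\mu}$, and it is busy with probability at most $\mu$. Conditional on being busy, it is therefore a success with probability at least $4^{-\theta}=1/\sqrt{\log n}$. There are at most $n\le\nu$ successes in total. Hence at most $4\nu\sqrt{\log n}$ of these slots are busy, except with probability $e^{-\nu}$.

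Adding the three bounds proves the lemma. ∎

### 4.2 Latency

The set of busy slots depends on the target's own choices. The next lemma shows that this dependence does no harm.

**Lemma 4.** *Fix the adversary's random choices, the schedules of all other parties, and the target's choices before phase $j$. The probability that the target fails throughout phase $j$, while at most $B$ slots of that phase are busy, is at most $(eB/2^j)^{s_j}$.*

*Proof.* Call a slot of the phase *occupied* if a party other than the target transmits in it. Number the occupied slots in order of time. On the event in question, the target's $s_j$ slots are all occupied, so their numbers form an $s_j$-element subset of $\{1,\dots,\lfloor B\rfloor\}$.

This subset determines the target's choices. Indeed, take two different choice vectors in the event, and let $t$ be the first slot in which only one of them transmits. The two executions agree before $t$. Slot $t$ is therefore occupied in both and has the same number in both. That number belongs to exactly one of the two subsets.

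There are $(2^j/s_j)^{s_j}$ equally likely choice vectors and at most $(eB/s_j)^{s_j}$ subsets. ∎

*Proof of Theorem 1.* Let $j_0$ be the least integer with $2^{j_0}\ge16eC_0F_g(n)$. Then $\log n\le j_0\le2\log n$, so $B_{j_0}\le8C_0F_g(n)$. For $i\ge0$, admissibility gives
$$B_{j_0+i}\le2(1+i/j_0)^3B_{j_0}\le2^{1+i/4}B_{j_0}.$$
Hence $eB_{j_0+i}/2^{j_0+i}\le2^{-3i/4}$.

Let $Z$ be the target's latency. Apply Lemmas 3 and 4 to phases $j_0,\dots,j_0+k$, and use $s_{j_0}\ge g(\log n)/2$. This gives
$$\mathbb P[Z\ge2^{j_0+k+1}]\le2^{-3g(\log n)k^2/16}+e^{-n}.$$
The right-hand side is at most $n^{-c}$ for $k=\big\lceil\sqrt{6(c+1)\log n/g(\log n)}\,\big\rceil$. Since $g(\log n)\le\log n$, constant factors can be absorbed into the exponent, and the second claim follows.

For the expectation, we use only the last two of these phases. For $k\ge1$,
$$\mathbb P[Z\ge2^{j_0+k+1}]\le2^{-3(2k-1)/4}+6e^{-(n+j_0+k-1)}.$$
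Multiplying by $2^{j_0+k+2}$ and summing over $k$ gives $\mathbb E Z=O(2^{j_0})=O(F_g(n))$. ∎

## 5 The Limits of Correlation

We now show that no protocol improves on Theorem 1. All adversaries in this section are oblivious.

**Theorem 2.**

1. *There is an absolute constant $\delta>0$ such that every protocol has $E(n)\ge\delta F_1(n)$ for infinitely many $n$.*
2. *For all $c>0$ and $K\ge0$ there is $\delta(c,K)>0$ with the following property. Let $g$ be admissible, and suppose that a protocol satisfies*
$$L(n,n^{-c})\le F_g(n)\,2^{K\sqrt{\log n/g(\log n)}}$$
*for all large $n$. Then $L(n,1/2)\ge\delta(c,K)F_g(n)$ for infinitely many $n$.*

If $L(n,1/2)>n\log^2n$ infinitely often, both conclusions are immediate. We therefore assume the hypothesis of Lemma 2.

A *level* $\ell$ is a power of two that is sufficiently large in terms of the protocol, $c$, and $K$. At level $\ell$, a schedule is *moderate* if $|A\cap[1,2^{3\ell}]|\le\ell^5$. By Lemma 2, a schedule is moderate with probability at least $1-81/\ell$.

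We measure the adversary's power by the number of slots it can jam per party. Say that $\varphi>0$ is *attainable at level $\ell$* if the following holds for every integer $T\in[2^\ell,2^{3\ell}]$: some adversary wakes at most $T/\varphi$ parties and makes each individual slot of $[1,T]$ busy with probability at least $1-\ell^{-6}$.

Because there is no global clock, such a jam can be shifted to any interval of length $T$. By Lemma 1, it remains effective when other parties are added.

### 5.1 From Jamming to Many Cells

A *ladder of weight $J$* at level $\ell$ consists of powers of two $r_1<\dots<r_{k+1}\le2^{3\ell}$, with $k\ge4\log\ell$, and a rule that assigns to each schedule $A$ sets
$$M_i\subseteq A\cap(r_i,r_{i+1}/2],\qquad i=1,\dots,k.$$
For each $i$, we require that:

- distinct elements of $M_i$ are at least $r_i$ apart;
- $M_i$ is empty unless $A$ is moderate;
- $\mathbb E|M_i|\ge J/k$.

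**Lemma 5.** *Let $\varphi\in[1/\ell,\ell^2]$ be attainable at level $\ell$. Let $w\le\ell^{2/3}$ and $y\le\ell/2$ be positive integers, and put $\pi=2^{-(w+1)(y-1)}$. Suppose that*
$$L(n,\pi/8)\le2^wn\varphi/3\qquad\text{for all }n\in[2^\ell,2^{4\ell}].\tag{2}$$
*Then there is a ladder of weight $\ell y/(16w)$ at level $\ell$.*

*Proof.* Let $T$ be a power of two with $2^{2\ell}\le T$ and $2^wT\le2^{3\ell}$. Partition $(T,2^wT]$ into $(2^w-1)\ell$ cells of length $T/\ell$. We first show that a typical schedule meets at least $y$ cells.

Consider the following adversary. It wakes the target at time $0$, jams $[1,T]$, and jams $\ell$ distinct cells chosen uniformly at random. It uses separate parties for each jam. In total it wakes at most $n=\lfloor2T/\varphi\rfloor+1\le3T/\varphi$ parties, and $n\in[2^\ell,2^{4\ell}]$. By (2), the target's latency exceeds $2^wT$ with probability at most $\pi/8$.

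Now condition on a moderate target schedule that meets at most $y-1$ cells. All of these cells are chosen with probability at least
$$\Big(\frac{\ell/2}{2^w\ell}\Big)^{y-1}=\pi.$$
If they are, then all of the target's attempts up to age $2^wT$ fail with probability at least $1-\ell^5\ell^{-6}\ge1/2$. Such schedules therefore have total probability at most $1/4$.

Thus, with probability at least $1/2$, the schedule is moderate and meets at least $y$ cells. In that case, select one of its elements from each cell it meets, keeping only the even cells or only the odd cells, whichever gives more. Otherwise select nothing. The selected elements are at least $T/\ell$ apart, and their expected number is at least $y/4$.

To assemble the ladder, let
$$q=\Big\lceil\frac{\log\ell}{w}\Big\rceil,\qquad W=\log\ell+q(w+1),\qquad k=\Big\lfloor\frac\ell W\Big\rfloor,\qquad r_i=2^{2\ell+(i-1)W}.$$
Since $W\le3qw=O(\ell^{2/3})$, we have $k\ge\ell/(4qw)$ and $k\ge4\log\ell$.

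Let $M_i$ be the union of the selections for $T=\ell r_i2^{p(w+1)}$, where $p=0,\dots,q-1$. The corresponding intervals $(T,2^wT]$ lie in $(r_i,r_{i+1}/2]$ and are at least $r_i$ apart. Finally,
$$k\,\mathbb E|M_i|\ge\frac{kqy}{4}\ge\frac{\ell y}{16w}.\qquad∎$$

### 5.2 From Many Cells to Jamming

A ladder forces expansion, however its elements are correlated. We write $D-M=\{u-a:u\in D,\ a\in M\}$.

**Lemma 6.** *Consider a ladder of weight $J\le\ell^2$, and let $M=\bigcup_iM_i$. Every set $D$ of at most $J/8$ integers satisfies $\mathbb E|D-M|\ge J|D|/16$.*

We prove this in Appendix A.1. The idea is that a small set $D$ can be substantially spread out at only a few of the scales $r_i$.

Now fix a ladder at level $\ell$ with weight $J\in[\ell/\log^3\ell,\ \ell^2]$, and fix $T\in[2^{4\ell},2^{12\ell}]$. Put
$$r=2^{3\ell},\qquad\Lambda=\log\ell+\frac\ell J,\qquad\rho=\frac{2^{14}\Lambda}{J},\qquad d=\Big\lfloor\frac J{16}\Big\rfloor.$$
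Note that $\ell^{-2}\le\rho\le1$.

At each time in $[-r,T]$, wake an independent Poisson number of parties with mean $\rho$. If such a party is woken at time $\tau$ and has a moderate schedule $A$, call $\tau+(A\cap[1,r])$ its *edge*. Two slots are *adjacent* if some edge contains both. A set of slots is *connected* if it induces a connected graph.

A *hole at $u$* is a non-empty set $D\subseteq[1,T]$ such that $|D|\le2d$, at most $|D|$ edges meet $D$, and $D\cup\{u\}$ is connected. Edges of different parties are counted separately.

**Lemma 7.** *For every slot $u$ and every $j\ge1$, the probability that there is a hole of size $j$ at $u$ is at most $2^{-500\Lambda j}$.*

This follows from Lemma 6 by a first-moment calculation, given in Appendix A.2. We use it to show that escapes remain isolated.

**Lemma 8.** *If there is a ladder of weight $J\in[\ell/\log^3\ell,\ \ell^2]$ at level $\ell$, then $J/(2^{15}\Lambda)$ is attainable at level $4\ell$.*

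*Proof.* Use the Poisson parties above. In addition, block each slot of $[-r,0]$ by brute force with failure probability $2^{-5\ell}$. This takes $O(r\ell)=o(\rho T)$ further parties.

Except with probability $O(2^{-\ell})$, the following three statements hold:

1. At most $2\rho T$ parties are used.
2. Every slot of $[-r,0]$ is a collision.
3. There is no hole of size at least $d$ at any slot of $[1,T]$.

The first follows from Chebyshev's inequality, and the second from a union bound. For the third, we have $\Lambda d\ge\ell/32$, so Lemma 7 bounds the failure probability by $2^{12\ell}\cdot2\cdot2^{-15\ell}$.

Assume these statements. We claim that there is a hole at every quiet slot $u\in[1,T]$. Define recursively
$$C(u)=\{u\}\cup\bigcup_vC(v),$$
where $v$ ranges over the slots before $u$ in which a party whose edge contains $u$ succeeded. Each such $v$ is quiet and lies in the same edge as $u$. By statement 2, it also lies in $[1,T]$. So $C(u)$ is well defined and connected.

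A party whose edge contains the quiet slot $u$ has either succeeded earlier or succeeds in $u$. By induction, every edge that meets $C(u)$ belongs to a party that succeeds in a slot of $C(u)$. This property is preserved under unions. Different parties succeed in different slots, so any union $D$ of sets $C(\cdot)$ is met by at most $|D|$ edges.

Suppose that $|C(u)|>d$ for some quiet $u$, and take the earliest such slot. The sets $C(v)$ in its definition each have size at most $d$, and their union has size at least $d$. Adding them one at a time, we reach a union $D$ with $d\le|D|<2d$. The set $D\cup\{u\}$ is connected, so $D$ is a hole at $u$. This contradicts statement 3.

Hence $|C(u)|\le d$ for every quiet $u$, and $C(u)$ itself is a hole at $u$. This proves the claim.

By Lemma 7, a given slot of $[1,T]$ therefore fails to be busy with probability at most $2\ell^{-500}+O(2^{-\ell})\le(4\ell)^{-6}$. Thus $1/(2\rho)=J/(2^{15}\Lambda)$ is attainable at level $4\ell$. ∎

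### 5.3 Iterating the Two Steps

*Proof of Theorem 2.* In part 2, we may assume $c\le1$. In part 1, we may assume $E(n)\le F_1(n)$ for all large $n$, and we set $g\equiv1$, $c=1$, and $K=0$.

Let $f_\ell=g(\ell)\ell/\log\ell$. Admissibility gives $f_\ell\le\ell^2$ and $f_{4\ell}\le16f_\ell$. For $n\in[2^\ell,2^{4\ell}]$, it also gives
$$F_g(n)\le16nf_\ell\qquad\text{and}\qquad\frac{\log n}{g(\log n)}\le\frac{4\ell}{g(\ell)}.\tag{3}$$

Suppose that $\varphi=f_\ell/x$ is attainable at level $\ell$, where $1\le x\le\ell f_\ell$. Put $z=\log x+2K+10$, so that $z=O(\log\ell)$. We choose the parameters of Lemma 5 as follows.

*Part 1.* Take $y=1$ and $w=\lceil\log x+9\rceil\le z$. By (3), $L(n,1/8)\le8E(n)\le128xn\varphi$, so (2) holds.

*Part 2.* Let $b=\sqrt{\ell/g(\ell)}\ge1$, and take
$$w=\lceil\log x+2Kb+6\rceil\le zb,\qquad y=\Big\lceil\frac{c\ell}{4w}\Big\rceil.$$
Then $\pi/8\ge2^{-c\ell/2}/8\ge n^{-c}$. By (3), $L(n,\pi/8)\le16xn\varphi\,2^{2Kb}$, so (2) holds again.

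In both cases $w\le\ell^{2/3}$ and $y\le\ell/2$. Lemma 5 gives a ladder of weight
$$J=\frac{\ell y}{16w}\ge\frac{c\,g(\ell)\,\ell}{64z^2}.$$
This weight lies in $[\ell/\log^3\ell,\ \ell^2]$, and $\Lambda\le65z^2(\log\ell)/c$. By Lemma 8, $f_{4\ell}/\psi(x)$ is attainable at level $4\ell$, where
$$\psi(x)=2^{32}c^{-2}(\log x+2K+10)^4.$$
Since $1\le\psi(x)\le4\ell f_{4\ell}$, the step can be repeated.

To start the iteration, note that brute force makes $1/\ell$ attainable at any large level. This corresponds to $x=\ell f_\ell$.

The function $\psi$ is increasing, and there is a constant $x_*=x_*(c,K)$ such that $\psi(x)\le x/2$ for all $x\ge x_*$. After finitely many steps, $x$ is therefore at most $x_*$ and remains so. Hence $f_\ell/x_*$ is attainable at infinitely many levels.

At such a level, let $T=2^{2\ell}$, jam $[1,T]$, and wake the target at time $0$. This takes at most $n=\lfloor Tx_*/f_\ell\rfloor+1$ parties. With probability at least $1-82/\ell$, the target's schedule is moderate and all its attempts up to age $T$ fail. By (3),
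$$L(n,1/2)\ge T\ge\frac{nf_\ell}{2x_*}\ge\frac{F_g(n)}{32x_*}.$$
This proves part 2. Part 1 follows from $E(n)\ge L(n,1/2)/2$. ∎

**Corollary 1.** *The four bounds in the last column of the table in Section 1.1 hold.*

*Proof.* For the first row, take $g(x)=x$. Theorem 1 gives the upper bound. For the lower bound, either $L(n,n^{-c})>F_g(n)$ infinitely often, or Theorem 2 applies with $K=0$. In the latter case, use $L(n,n^{-c})\ge L(n,1/2)$.

The second row follows from Theorem 1 with $g\equiv1$ and part 1 of Theorem 2.

For the third row, take the admissible function $g(x)=9x/(3+\log x)^2$. Then $\sqrt{x/g(x)}=1+\frac13\log x$, and the two theorems give matching bounds.

For the fourth row, $g\equiv1$ gives the upper bound. Conversely, suppose that $E(n)\le CF_1(n)$ for all large $n$. Let $C'=\max\{1,3C/\delta(c,1)\}$ and $g(x)=\min\{x,C'\}$. For large $n$,
$$L(n,1/2)\le2CF_1(n)<\delta(c,1)F_g(n).$$
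So the hypothesis of part 2 of Theorem 2 fails for $K=1$. Hence $L(n,n^{-c})>n\,2^{\sqrt{(\log n)/C'}}$ infinitely often. ∎

## 6 Conclusion

We have determined the optimal latency of acknowledgement-based protocols without a global clock. Correlation does not improve the order of the expected latency or of the high-probability latency on its own. It does improve the trade-off between them, and placing consecutive attempts in different windows already achieves all that is possible. In particular, windowed binary exponential backoff has optimal expected latency among all protocols. Subject to that, its high-probability latency is optimal up to the constant in the exponent.

We have made no attempt to optimize constants. Our lower bound also relies on the fact that a party's schedule has the same distribution whenever it wakes up. It would be interesting to know how much information about global time is needed to overcome it.

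## A Proofs Deferred from Section 5

### A.1 Proof of Lemma 6

We may assume that $D$ is non-empty. Let $U$ be uniform on $D$, and let $H_i$ be the entropy of $\lfloor U/r_i\rfloor$. The underlying partitions of the integers are nested. The differences $H_i-H_{i+1}$ are therefore non-negative, and their sum is at most $\log|D|\le2\log\ell\le k/2$. So at least $k/2$ indices $i$ satisfy $H_i-H_{i+1}\le1$. Call these indices *good*.

Fix a good $i$. In each part of length $r_{i+1}$, keep only the part of length $r_i$ that contains the most points of $D$. A distribution of entropy $H$ has an atom of mass at least $2^{-H}$. By Jensen's inequality, we thus keep at least half of $D$.

Next keep only the even or only the odd parts of length $r_{i+1}$, whichever retains more points. This leaves a set $D_i$ with $|D_i|\ge|D|/4$. Any two of its points are at distance less than $r_i$ or more than $r_{i+1}$. The sets $D_i$ do not depend on the schedule.

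Consider the pairs $(u,a)\in D_i\times M_i$ over all good $i$. Their expected number is at least
$$\frac k2\cdot\frac{|D|}4\cdot\frac Jk=\frac{J|D|}8.$$
We bound the number of coincidences $u-a=u'-a'$ between distinct pairs. We may assume $a>a'$, so that $u-u'=a-a'>0$.

The elements $a$ and $a'$ cannot lie in the same $M_i$. Their difference would then be in $[r_i,r_{i+1}/2]$, and $D_i$ has no such difference.

Among pairs $a>a'$ from different sets of the ladder, the difference determines the pair. To see this, suppose that $a-a'=b-b'$, where $a\in M_i$, $b\in M_j$, $j\le i$, and $a',b'$ come from sets below those of $a,b$ respectively. Then $a',b'\in(0,r_i/2]$, so $|a-b|<r_i/2$. If $j<i$, this contradicts $a>r_i$ and $b\le r_i/2$. If $j=i$, it forces $a=b$, and hence $a'=b'$.

Each two-element subset of $D$ thus accounts for at most one coincidence. Since $|D|\le J/8$,
$$\mathbb E|D-M|\ge\frac{J|D|}8-\frac{|D|^2}2\ge\frac{J|D|}{16}.\qquad∎$$

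### A.2 Proof of Lemma 7

We may assume $j\le2d\le J/8$. The edges form a Poisson process $\Pi$. Let $\kappa$ be its intensity measure. Each edge has at most $m=\ell^5$ slots, and the edges through a given slot have total intensity at most $\rho m\le m$.

Fix $D\subseteq[1,T]$ of size $j$. Every wake-up time in $D-M$ lies in $[-r,T]$. By Lemma 6, the number of edges meeting $D$ is therefore Poisson with mean at least $\rho Jj/16=2^{10}\Lambda j$. By (1),
$$\mathbb P[\text{at most }j\text{ edges meet }D]\le2^je^{-512\Lambda j}.\tag{4}$$

If $D$ is a hole at $u$, we can list the slots of $D\setminus\{u\}$ so that each shares a *witness* edge with $u$ or with an earlier slot in the list. The list has length $j-1$ or $j$, and witnesses may repeat.

To count such lists, we use the multivariate Mecke formula [11, Theorem 4.4]. It states that, for non-negative measurable $h$,
$$\mathbb E\sum_{e_1,\dots,e_i\in\Pi\text{ distinct}}h(e_1,\dots,e_i,\Pi)=\int\mathbb E\,h\big(e_1,\dots,e_i,\Pi+\delta_{e_1}+\dots+\delta_{e_i}\big)\,d\kappa^i.$$
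We apply it to the distinct witnesses, separately for each pattern of repetitions. Adding edges can only make the event in (4) less likely, so (4) bounds the probability inside the integral.

It remains to sum over the slots of the list and integrate over the witnesses. A new witness must meet one of at most $j$ known slots, which has intensity at most $jm$. It then offers at most $m$ choices for the next slot. Reusing a witness offers at most $jm$ choices in total. Each step therefore contributes a factor of at most $2jm^2$.

Allowing for the two possible lengths of the list, the probability of a hole of size $j$ at $u$ is at most
$$2\,(2jm^2)^j\,2^je^{-512\Lambda j}\le(8jm^2)^j\,2^{-512\Lambda j}.$$
Finally, $8jm^2\le Jm^2\le\ell^{12}\le2^{12\Lambda}$, which gives the claim. ∎
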